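\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NC}{\operatorname{N}_1}
\newcommand{\ND}{\operatorname{N}^1}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sR}{\mathcal{R}}

\title{Higher Lefschetz defects and Picard numbers of Fano manifolds
without small contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\noindent Let $X$ be an $n$-dimensional Fano manifold with no small extremal
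ray. We show that the curves on a subvariety of codimension $j$ span a
subspace of $\NC(X)$ of codimension less than $27j/2$, for every $n$. We also
prove the sharp bounds $\rho_X\leq 9n/2$ for $n$ even and
$\rho_X\leq(9n-7)/2$ for $n$ odd.
\end{abstract}

\section{Introduction}

A single extremal ray can control the Picard number of a Fano manifold $X$,
however large its dimension $n$ is. If $n\geq3$ and a ray contracts a divisor
to a point, then $\rho_X\leq3$ \cite{tsukioka,cas09}, and Fujita \cite{fujita}
classified the case of equality. If $n\geq 4$ and a ray contracts a divisor to
a curve, then $\rho_X\leq5$ \cite{cas09}. Casagrande explained the existence
of such bounds by a theorem of Lefschetz type. For a subvariety $Z\subset X$
put
\[
\delta(Z):=\rho_X-\dim\NC(Z,X).
\]
She proved in \cite{cas12} that $\delta(Z)\leq8$ when $Z$ is a divisor. This
also bounds the Picard number of a surface or a threefold onto which $X$ maps.
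To treat a divisor contracted to a variety of any given dimension, or an image
of any given dimension, one wants a bound for $\delta(Z)$ in terms of the
codimension of $Z$ alone.

When $Z$ is a point, this is the problem of bounding $\rho_X$ in terms of $n$.
Some bound exists by \cite{KMM}. The expected one is
\[
b(n):=\begin{cases}9n/2&\text{if $n$ is even,}\\
(9n-7)/2&\text{if $n$ is odd,}\end{cases}
\]
which is attained by products of del Pezzo surfaces of degree one and at most
one $\pr^1$. It holds for $n=3$ \cite{MoMu} and for $n=4$ \cite{cas22,cas24},
and the problem is open for $n\geq5$; see the introduction of \cite{HN}. Linear
bounds are known for toric varieties \cite{cas06,HN} and, through the
generalized Mukai inequality \cite{openai}, for pseudoindex at least two.

We treat both problems, in every dimension, for Fano manifolds without small
extremal rays. Equivalently, every movable divisor on $X$ is nef. Nothing is
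assumed about the fibers or the targets of the remaining contractions.

\begin{thm}[Main Theorem]\label{mainthm}
Let $X$ be an $n$-dimensional Fano manifold with no small extremal ray.
\begin{enumerate}[\rm(1)]
\item\label{main1} We have $\rho_X\leq b(n)$.
\item\label{main2} Every closed subvariety $Z\subset X$ of codimension $j\geq1$
satisfies
\[
\delta(Z)\leq b(3j-1)<\frac{27}{2}\,j.
\]
\item\label{main3} If $X$ has an extremal ray of type $(n-1,k)$, then
$\rho_X\leq b(3k+2)+1$. If $X$ maps onto a projective variety $Y$ of dimension
$k\geq1$, then $\rho_Y\leq b(3k-1)$.
\end{enumerate}
\end{thm}

\begin{remark}
Part (\ref{main1}) is sharp for every $n$. The other bounds have the right
order of growth, although we do not expect their constants to be optimal. For
example, a product of $j$ curves in a product of $j$ del Pezzo surfaces of
degree one has $\delta=8j$. Our proof does not cover Fano manifolds with small
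rays, and we leave both problems open for them.
\end{remark}

The closest earlier results are those of Nikulin \cite{nikulin}, who applied
the combinatorics of hyperbolic polyhedra to singular Fano threefolds without
small rays, and of Casagrande \cite{cas24}, who handled fourfolds without small
rays by finding del Pezzo surfaces among the centers of divisorial
contractions. We use both ideas. We prove (\ref{main1}) for germs of
contractions, which allows induction on the dimension. By intersecting
exceptional divisors we reach a surface whose nef cone behaves like that of a
del Pezzo surface. Part (\ref{main2}) is then reduced to a germ of dimension at
most $3j-1$.

\medskip

\noindent\textbf{Notation and terminology.}
Fano manifolds are defined over $\C$. We use the relative cone and contraction
theorems as in \cite{KoMo}. The contraction of an extremal ray $R$ is denoted
by $\varphi_R$. If $R$ is divisorial, $E_R$ is its exceptional prime divisor,
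and $R$ is \emph{of type $(n-1,k)$} when $\dim\varphi_R(E_R)=k$. Two divisorial
rays $R$, $R'$ are \emph{orthogonal} if $E_R\cdot R'=E_{R'}\cdot R=0$.

Numerical classes have real coefficients. For a closed subset $A$, we write
$\NC(A)$ for the span of the classes of the complete curves of $A$, taken in
$\NC$ of the ambient variety; thus $\NC(Z)=\NC(Z,X)$. Points need not be
closed, and $\dim y$ is the dimension of the closure of a point $y$.

\section{Preliminaries}

Take a projective morphism $f$ of normal varieties over a field of
characteristic zero, with $f_*\sO=\sO$, whose source is smooth of dimension $n$
and has $f$-ample anticanonical divisor. Localize it at a closed point of the
target. We call the result $X\to T$ a \emph{germ of dimension $n$} if it has no
small extremal ray. The manifolds of Theorem \ref{mainthm} are germs with
$T=\Spec\C$.

Let $X\to T$ be a germ. Its closed fiber $\Gamma$ is connected, contains all
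complete curves, and meets every nonempty closed subset. Numerical classes and
contractions are taken over $T$. The cone $\NE(X)$ is polyhedral, and every nef
class defines a contraction. For a contraction $g\colon X\to Y$, the cone
$\NE(Y)$ is the image of $\NE(X)$, and we identify $\ND(Y)$ with the subspace
of $\ND(X)$ vanishing on the contracted curves. A prime divisor whose class
lies in $\ND(Y)$ is the pullback of an effective Cartier divisor on $Y$, which
we denote by the same letter. We use the following elementary facts freely.
\begin{itemize}
\item A prime divisor which is negative on an extremal ray $R$ equals $E_R$.
\item If $B$ is effective and $-B$ is nef on a connected complete subscheme
$F$, then the support of $B$ contains $F$ or is disjoint from $F$.
\item If $\varphi_R(A)=\varphi_R(A')$, then $\NC(A)+\R R=\NC(A')+\R R$. In
particular, if $A\subset E_R$ is a union of fibers and $E$ is a prime divisor
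with $E\cdot R>0$, then $\NC(A)=\NC(A\cap E)+\R R$.
\end{itemize}

We also need a known result on one-dimensional fibers.

\begin{lemma}[{\cite[Lemma 2.12 and Theorem 4.1]{AW}; see also
\cite[\S2]{cas09}}]\label{aw}
Let $R$ be a divisorial ray. Near a fiber which has a one-dimensional
irreducible component, $\varphi_R$ is the blowing up of a smooth variety along
a smooth subvariety of codimension two.
\end{lemma}

We call a divisorial ray $R$ \emph{short} if such a fiber exists, and
\emph{long} otherwise. For a short ray, let $\beta_R\in R$ be the class of a
geometric fiber $\pr^1$. Then $-K_X\cdot\beta_R=1$, $E_R\cdot\beta_R=-1$, and
every divisor has integral degree on $\beta_R$.

\begin{lemma}\label{local}
Let $g\colon X\to Y$ be a contraction and $y\in Y$. Then
$X_y:=X\times_Y\Spec\sO_{Y,y}$ is a germ of dimension $n-\dim y$. The
restriction $\ND(X)\to\ND(X_y)$ is surjective, and its kernel $U(y)$ is spanned
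by the prime divisors disjoint from $g^{-1}(y)$.
\end{lemma}

\begin{proof}
Adjoining to the ground field a lift of a transcendence basis of the residue
field makes $y$ a closed point. The absence of small rays is equivalent to the
following condition: the divisor of zeros of every nonzero rational function is
nef. Indeed, if this divisor is negative on an extremal ray, the locus of the
ray lies in both the zeros and the poles. Conversely, for a small ray there is
a linear system without fixed components which is negative on it. Since nef
divisors on $X$ are semiample, the condition passes to $X_y$. Finally, divisors
on $X_y$ extend to $X$, and numerically trivial divisors on $X_y$ are
principal.
\end{proof}

Thus $U(y)$ consists of the classes which are numerically trivial on
$g^{-1}(y)$. It can only shrink when $y$ is specialized or is mapped forward by
a further contraction. It vanishes on a divisorial ray $R$ if $g$ contracts $R$
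and $y\in g(E_R)$. We always have $\ND(Y)\subset U(y)$, and we say that $g$ is
\emph{full at $y$} if equality holds.

\begin{lemma}\label{cover}
Let $g\colon X\to Y$ be the contraction defined by a nef class $P$, and let
$y\in Y$.
\begin{enumerate}[\rm(1)]
\item\label{cover1} For $D\in U(y)$ and small $\varepsilon>0$, the class
$P+\varepsilon D$ is the sum of a nef class in $U(y)$ and a nonnegative
combination of non-nef prime divisors in $U(y)$.
\item\label{cover2} If $y'\in Y$ is a closed point and $U(y)\not\subset U(y')$,
then $g^{-1}(y')$ is covered by prime divisors in $U(y)$, each of which is
negative on some curve of $g^{-1}(y')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a prime divisor disjoint from $g^{-1}(y)$. Choose an effective
Cartier divisor $A$ on $Y$ containing $g(B)$ but not $y$. All components of
$g^*A$ lie in $U(y)$, and
\[
P-\varepsilon B=(P-\varepsilon g^*A)+\varepsilon(g^*A-B).
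\]
So (\ref{cover1}) holds for $D=\pm B$, and hence in general by convexity.

For (\ref{cover2}), choose $B\notin U(y')$. Let $B'$ be the part of $g^*A$
formed by the components which are not nef on $g^{-1}(y')$. Since $g^*A$ is
numerically trivial on this fiber and $B$ is not, we have $B'\neq0$. Moreover
$-B'$ is nef on the fiber. So $B'$ contains the fiber.
\end{proof}

The next proposition produces a divisorial ray meeting a prescribed subset. It
is the main tool for both parts of the proof. Fix a contraction
$g\colon X\to Y$, a closed subset $W\subset Y$, and a point $w\in W$ at which
$g$ is full. Fix also a set $\sR$ of extremal rays of $X$, one lying over each
extremal ray of $Y$.

For a nef class $P\in\ND(Y)$ with contraction $h$, put
$U(P,w):=U(h(w))\subset\ND(Y)$. If $P'\in U(P,w)$ is nef, its contraction maps
the fiber of $hg$ over $h(w)$ to a point, so $U(P',w)\subset U(P,w)$. We call
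$P$ \emph{$(W,w)$-minimal} if it is ample on $W$ and $U(P',w)=U(P,w)$ for every
nef $P'\in U(P,w)$ which is ample on $W$. For any nef $P$ which is ample on
$W$, the space $U(P,w)$ contains a $(W,w)$-minimal class.

Let $U\subset\ND(X)$ be a subspace and $R$ a divisorial ray. A divisorial ray
$R'$ is a \emph{$U$-partner} of $R$ if all of the following hold:
\begin{itemize}
\item $R$ and $R'$ are linearly independent as functionals on $U$;
\item $E_{R'}=E_R$ or $E_{R'}\cdot R>0$;
\item $E_R\cdot R'\leq0$ or $R'$ is long.
\end{itemize}

\begin{proposition}\label{key}
Let $P$ be $(W,w)$-minimal, put $U:=U(P,w)$, and let $0\neq D\in U$ be
numerically trivial on $W$. Then there are a nef class $P'\in U$, ample on $W$,
and a divisorial ray $R\in\sR$ such that $P'\cdot R=0$, $E_R\in U$ and
$E_R\cap W\neq\emptyset$. Moreover, one of the following holds:
\begin{enumerate}[\rm(A)]
\item $D\cdot R\neq0$;
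\item $R$ is long, or $R$ has a $U$-partner $R'\in\sR$ with $P'\cdot R'=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sP$ be the polyhedral cone generated by the nef classes in $U$ and the
non-nef prime divisors in $U$ which are disjoint from $W$. A nonzero effective
divisor $B$ with $-B$ nef contains $\Gamma$, so it meets $g^{-1}(W)$. Hence
$\sP$ contains no line. After changing the sign of $D$ if necessary, there is
therefore a largest $t\geq0$ with $H:=P+tD\in\sP$. Write $H=Q+B$ as in the
definition of $\sP$, with $Q$ nef. Since $Q\equiv P$ on $W$, minimality gives
$U(Q,w)=U$.

For small $\varepsilon\geq0$, consider the nonnegative combinations $B'$ of
non-nef prime divisors in $U$ such that $H+\varepsilon D-B'$ is nef. They exist
by Lemma \ref{cover} (\ref{cover1}) applied to $Q$. At most one prime divisor
is negative on a given extremal ray, so they are closed under taking
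coefficientwise minima. Thus there is a least one, $B_\varepsilon$. (This is
Bauer's construction of the Zariski decomposition \cite{bauer}.)

The coefficients of $B_\varepsilon$ are the values of linear programs with
parameter $\varepsilon$, so they are continuous in $\varepsilon$. Also
$B_0\leq B$ is disjoint from $W$. Hence we can fix a small $\varepsilon>0$ such
that the nef class
\[
P':=H+\varepsilon D-B_\varepsilon
\]
is ample on $W$. Since $B_\varepsilon$ is least, every nonzero effective
divisor supported in $B_\varepsilon$ is negative on some ray of $\sR$ on which
$P'$ vanishes.

Write $B_\varepsilon=B^++B^-$, where $B^+$ consists of the components meeting
$W$. By the choice of $t$ we have $B^+\neq0$. Take $R\in\sR$ with
$P'\cdot R=0$ and $B^+\cdot R<0$. Then $E_R$ is a component of $B^+$.

We may assume that $D\cdot R=0$ and that $R$ is short. Since $E_R$ is not a
component of $B$, we have $B_\varepsilon\cdot\beta_R=H\cdot\beta_R\geq0$. So
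some component $E'$ of $B^-$ has $a:=E'\cdot\beta_R\geq1$. The divisor
$aE_R+E'\in U$ vanishes on $R$, and it is negative on some $R'\in\sR$ with
$P'\cdot R'=0$. Hence $R$ and $R'$ are independent on $U$, and $E_{R'}$ is
$E_R$ or $E'$. In the first case $E_R\cdot R'<0$. In the second case, if $R'$
is short, then $a(E_R\cdot\beta_{R'})<1$, and so $E_R\cdot R'=0$. Thus $R'$ is
a $U$-partner of $R$.
\end{proof}

To count these rays we use chains of fibers, in the manner of \cite{wisn}.

\begin{lemma}\label{tower}
Let $G\subset\Gamma$ be irreducible and closed, let $U\subset\ND(X)$ be a
subspace vanishing on $\NC(G)$, and let $R$ be a divisorial ray with $E_R\in U$
and $E_R\cap G\neq\emptyset$.
\begin{enumerate}[\rm(1)]
\item There is an irreducible closed $G'\supset G$ in $\Gamma$ with
$\dim G'\geq\dim G+1$ and $\NC(G')=\NC(G)+\R R$. If $R$ is long, then
$\dim G'\geq\dim G+2$.
\item If $R$ has a $U$-partner $R'$, there is an irreducible closed
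$G''\supset G$ in $\Gamma$ with $\dim G''\geq\dim G+2$ and
$\NC(G'')\subset\NC(G)+\R R+\R R'$.
\end{enumerate}
The new variety lies in every closed set which contains $G$ and is a union of
fibers of each contraction involved.
\end{lemma}

\begin{proof}
Put $\varphi:=\varphi_R$. Since $E_R$ is numerically trivial on $G$, it
contains $G$, and $\varphi$ is finite on $G$. Take an irreducible component,
through the generic point of $G$, of the fiber of $\varphi$. Its closure $G'$
satisfies (1).

For (2) we may assume that $\dim G'=\dim G+1$. By Lemma \ref{aw}, the map
$E_R\to\varphi(E_R)$ is a $\pr^1$-bundle near the generic point of
$\varphi(G)$. Choose an irreducible closed $A\subset G'\cap E_{R'}$ with
$\varphi(A)=\varphi(G)$. The fiber of $\varphi_{R'}$ through the generic point
of $A$ lies in $E_R$, or else all its components have dimension at least two.
So its intersection with $E_R$ has a positive-dimensional component through
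that point. Let $A'\supset A$ be the closure of this component.

Then $\NC(A')=\NC(A)+\R R'$ is not contained in $\NC(G)+\R R$, so
$\varphi(A')\supsetneq\varphi(G)$. Let $G''$ be the closure of the restriction
of the $\pr^1$-bundle to $\varphi(A')$.
\end{proof}

An intersection of exceptional divisors might be reducible or of excess
dimension. The next two lemmas give the control that we need. In both,
$\sigma=\{R_1,\dots,R_p\}$ is a set of pairwise orthogonal divisorial rays,
$E_i:=E_{R_i}$, and $S:=E_1\cap\dots\cap E_p$. We put $S:=X$ if $p=0$.

\begin{lemma}\label{escape}
Let $g\colon X\to Y$ contract the rays of $\sigma$, and let $R$ be a divisorial
ray with $E_R\in\ND(Y)$. Let $y\in g(S)\cap E_R$ be a closed point such that
the fibers of $\varphi_R$ meeting $S\cap g^{-1}(y)$ are one-dimensional. Then
there is no neighborhood of $y$ in which $g(S)$ is contained in $E_R$.
\end{lemma}

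\begin{proof}
We may assume $p\geq1$. Let $G_0$ be a closed point of $S\cap g^{-1}(y)$.
Inductively, let $G_i$ be the closure of a curve in the fiber of
$\varphi_{R_i}$ over the generic point of $\varphi_{R_i}(G_{i-1})$. By
orthogonality, $G_i\subset S\cap g^{-1}(y)$ has dimension $i$, and the
projection formula gives $E_1\cdots E_i\cdot G_i\neq0$. Put $G:=G_p$.

Suppose that the assertion fails. By Lemma \ref{aw}, in a neighborhood of $G$
the divisor $E_R$ is smooth and contains $S$. In this neighborhood
$E_1\cdots E_p=\iota_*\alpha$, where $\iota$ is the inclusion of $E_R$ and
$\alpha$ is a Chow class of codimension $p-1$ on $E_R$. Since
$\iota^*\iota_*\alpha=c_1(\sO(E_R))\cdot\alpha$, the number
$E_1\cdots E_p\cdot G$ is the degree of $E_R$ on the $1$-cycle class
$\alpha\cap[G]$ of $G$. This degree is zero because $g(G)$ is a point, a
contradiction.
\end{proof}

\begin{lemma}\label{conic}
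Let $R$, $R'$ be short rays, orthogonal to the rays of $\sigma$, with
$E_R\cdot\beta_{R'}=E_{R'}\cdot\beta_R=1$. Assume that the nontrivial fibers of
$\varphi_R$ in $S$ are one-dimensional and are not contained in $E_{R'}$, and
likewise with $R$ and $R'$ exchanged. Let $Z\subset\Gamma$ be an irreducible
component of $S$ not contained in $\Delta:=E_R\cup E_{R'}$. Then $Z\cap E_R$ is
a union of fibers of $\varphi_R$.
\end{lemma}

\begin{proof}
We work over the algebraic closure of the ground field. Let $\ell$ be the fiber
of $\varphi_R$ through a closed point of $Z\cap E_R$. It lies in $S$ and meets
$E_{R'}$ transversally at one point. The fiber $\ell'$ of $\varphi_{R'}$
through that point meets $E_R$ transversally, and only there.

\'Etale locally near $C:=\ell\cup\ell'$, the divisor $\Delta$ consists of two
$\pr^1$-bundles glued along a section, with $C$ as a fiber. Since $\Delta$ has
degree zero on $\ell$ and $\ell'$, and $H^1(\sO_C)=0$, the normal bundle of $C$
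in $X$ is trivial. So $C$ has a universal deformation
$\pi\colon\mathcal C\to B$ with $B$ smooth of dimension $n-1$. After shrinking
$B$, the map $\mathcal C\to X$ is \'etale, and the reducible fibers of $\pi$
lie over $\Delta$.

Each $E_i$ has degree zero on $\ell$ and $\ell'$. So, after shrinking again,
the preimage of $S$ in $\mathcal C$ is $\pi^{-1}(B')$ for a closed subset $B'$.
As $\pi$ is flat, an irreducible component of $\pi^{-1}(B')$ which does not lie
over $\Delta$ is the full preimage of a component of $B'$. Hence $C\subset Z$.
\end{proof}

The number $9$ comes from the following lemma.

\begin{lemma}\label{hyp}
Consider a real quadratic space of signature $(1,r-1)$ with $r\geq7$, and a
polyhedral cone with nonempty interior contained in the closed positive cone.
Let its facets be given by inequalities $\beta\cdot x\geq0$, where
$\beta^2=-1/c_\beta<0$. Assume that $c_\beta(\beta\cdot\beta')\in\Z_{\geq0}$
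whenever $\beta\neq\beta'$.
\begin{enumerate}[\rm(1)]
\item\label{hyp1} For every $\beta$ there is $\beta'$ with
$c_\beta(\beta\cdot\beta')=c_{\beta'}(\beta\cdot\beta')=1$.
\item\label{hyp2} If some vector $\Lambda$ satisfies $\Lambda\cdot\beta=1$ for
all $\beta$, then $r\leq9$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone defines a polyhedron of finite volume in hyperbolic $(r-1)$-space. It
is right-angled, because $(\beta\cdot\beta')^2/(\beta^2\beta'^2)$ is an
integer. Its facets are right-angled polyhedra of dimension $r-2\geq5$. There
is no compact right-angled hyperbolic polyhedron of dimension greater than
four (see \cite{PV}), so every facet contains a cusp. The cross-section at a
cusp is a Euclidean box of dimension $k:=r-2$. So the facets through the cusp
form $k$ mutually orthogonal pairs $(\beta_i,\beta_i')$ of parallel facets.
This proves (\ref{hyp1}), and shows that $c_i:=c_{\beta_i}=c_{\beta_i'}$.

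For (\ref{hyp2}), each $\beta_i+\beta_i'$ is a multiple of the cusp vector and
has product $2$ with $\Lambda$. So these sums are all equal to one isotropic
vector $F$. Number the pairs so that $c_1$ is smallest. The vector $\Lambda$ is
interior to the cone, so $\Lambda^2>0$. The vector
$\Lambda_0:=\Lambda+\sum c_i\beta_i$ lies in the plane orthogonal to
$\beta_1,\dots,\beta_k$, and
\[
\Lambda_0^2=\Lambda^2+\sum c_i>kc_1.
\]
It is enough to prove $\Lambda_0^2\leq8c_1$. The facets $\beta_1,\dots,\beta_k$
cut out an edge starting at $F$. Consider its other end.

Suppose that it is a cusp. It is represented by $F'=\beta_1+\gamma$ for a facet
$\gamma\neq\beta_1'$. Then $F\cdot F'=\beta_1'\cdot\gamma+1/c_1\geq1/c_1$. Since
$\Lambda_0\cdot F=\Lambda_0\cdot F'=2$, we get
$\Lambda_0^2=8/(F\cdot F')\leq8c_1$.

Otherwise it is an ordinary vertex, lying on a facet $\gamma$ orthogonal to all
the $\beta_i$. Put $x:=\gamma\cdot F=\gamma\cdot\beta_1'>0$. By integrality,
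$c_\gamma x\geq1$ and $c_1x\geq1$. Write $\Lambda_0=u\gamma+vF$. The equations
$\Lambda_0\cdot F=2$ and $\Lambda_0\cdot\gamma=1$ give $u=2/x$ and
$vx=1+2/(c_\gamma x)\leq3$. Hence $\Lambda_0^2=u+2v\leq8/x\leq8c_1$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

The first step is the local form of Theorem \ref{mainthm} (\ref{main1}).

\begin{proposition}\label{germ}
Every germ $X\to T$ of dimension $n$ satisfies $\rho_X\leq b(n)$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Suppose that
$\rho_X>b(n)$. Let $y$ be a point in the target of any contraction, with
$e:=\dim y\geq1$. By Lemma \ref{local} and induction,
$\dim U(y)>b(n)-b(n-e)$. Hence
\begin{equation}\label{large}
\dim U(y)\geq2,\qquad\text{and}\qquad
\dim U(y)>\max\{9,e+1\}\ \text{ if }e\geq2.
\end{equation}

A \emph{stratum} is a pair $(\sigma,g)$, where $g\colon X\to Y$ is a
contraction and $\sigma$ is a set of pairwise orthogonal divisorial rays
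contracted by $g$, such that $S:=\bigcap_{R\in\sigma}E_R$ is nonempty and $g$
is full at every point of $M:=g(S)$. We call it \emph{saturated} if the
following holds:
\begin{quote}
if a prime divisor in $\ND(Y)$ meets $S$ and is negative on an extremal ray of
$Y$, then some extremal ray of $X$ lying over that ray is orthogonal to all
rays of $\sigma$.
\end{quote}
This condition passes from $g$ to $hg$ for any further contraction
$h\colon Y\to Y'$, since every extremal ray of $Y'$ lifts to one of $Y$.

The pair $(\emptyset,\mathrm{id}_X)$ is a saturated stratum. Among the
saturated strata with $\dim M\geq1$, fix $(\sigma,g)$ with $\rho_Y$ smallest.
Choose $\sR$ as in Section 2, using a lift orthogonal to $\sigma$ whenever the
condition provides one. We write $\bar R$ for the image in $\NE(Y)$ of
$R\in\sR$. If $R\in\sR$ is divisorial, $E_R\in\ND(Y)$ and $E_R$ meets $M$, then
$S$ is a union of fibers of $\varphi_R$. In that case
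\begin{equation}\label{ruled}
\text{each closed point of $M\cap E_R$ lies on a curve of $M\cap E_R$ with
class in $\bar R$.}
\end{equation}

\begin{claim}\label{divisorial}
Every $R\in\sR$ is divisorial, and $E_R\in\ND(Y)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{divisorial}]
Let $h\colon Y\to Y'$ contract $\bar R$. Suppose that $h(M)$ has dimension
zero, so that $\dim\NC(M)=1$. Take $w\in M$ with $\dim w\geq1$ and an
$(M,w)$-minimal class $P$. By \eqref{large}, some nonzero class in $U(P,w)$ is
trivial on $M$. Proposition \ref{key} then contradicts \eqref{ruled}.

So $\dim h(M)\geq1$. By the choice of our stratum, $hg$ is not full at some
$y\in h(M)$, and this forces $U(y)=\ND(Y)$. Apply Lemma \ref{cover}
(\ref{cover2}) to a closed point over which $h$ contracts a curve. We obtain a
prime divisor in $\ND(Y)$ which is negative on $\bar R$.
\end{proof}

\begin{claim}\label{span}
Let $h\colon Y\to Y'$ be a contraction such that $hg$ is full at a closed point
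$y'$, and let $\sR'\subset\sR$ consist of the rays contracted by $hg$. Let $W$
be a closed subset of $M\times_{Y'}\Spec\sO_{Y',y'}$ with $\dim W\geq1$. Assume
that $W$ contains a curve with class in $\bar R$ whenever $R\in\sR'$ and $E_R$
meets $W$. Then $\dim\NC(W)=\rho_Y-\rho_{Y'}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{span}]
We first work in the germ $X_{y'}$. By fullness,
$\ND(X_{y'})=\ND(X)/\ND(Y')$, and each $E_R$ with $R\in\sR'$ meets the closed
fiber. So the members of $\sR'$ are extremal rays of this germ, one over each
extremal ray of the localization of $Y$.

Take a closed point $w\in W$ and a $(W,w)$-minimal class $P$, and put
$U:=U(P,w)$. By Proposition \ref{key} and the assumption on $W$, no nonzero
class in $U$ is trivial on $W$. So every non-nef prime divisor in $U$ meets
$W$. By the assumption again, it is nonnegative on each ray of $\sR'$ on which
$P$ vanishes. Lemma \ref{cover} (\ref{cover1}), applied to $\pm D$ for
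$D\in U$, now shows that $U$ vanishes on those rays.

Return to $X$, and let $h_1\colon Y\to Y_1$ be the contraction over $Y'$ of the
face spanned by those rays. We have shown that $h_1g$ is full at $h_1(w)$.
Suppose that it is not full at some $y\in h_1(M)$. By Lemma \ref{cover}
(\ref{cover2}), some prime divisor in $U(y)\subset\ND(Y)$ contains $w$ and is
negative on a ray contracted by $h_1$. Then $W$ contains a curve contracted by
$h_1$, which is impossible since $P$ is ample on $W$.

Hence $(\sigma,h_1g)$ is a saturated stratum with $\dim h_1(M)\geq1$, and so
$h_1$ is an isomorphism. Thus $U=\ND(Y)/\ND(Y')$, and the claim follows.
\end{proof}

Taking $Y'=T$ and $W=M$, we get $\NC(M)=\NC(Y)$. So for every $R\in\sR$ the
divisor $E_R$ meets $M$, the ray $R$ is orthogonal to $\sigma$, and
\eqref{ruled} holds.

\begin{claim}\label{curves}
For every $R_1\in\sR$, the set $M\cap E_{R_1}$ is a union of finitely many
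complete curves with classes in $\bar R_1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{curves}]
\emph{Step 1: passing to a new saturated stratum.}
We write $E_l$ for $E_{R_l}$. Let $g_1\colon X\to Y_1$ be $g$ followed by the
contraction of $\bar R_1$. Then $(\sigma\cup\{R_1\},g_1)$ is a stratum.

Suppose that we have a stratum $(\sigma\cup\{R_l\},g_l\colon X\to Y_l)$ which
is not saturated. Choose $R_{l+1}\in\sR$ over an extremal ray of $Y_l$ where
the condition fails. Then $E_{l+1}\in\ND(Y_l)$ and $E_l\cdot R_{l+1}>0$. Let
$g_{l+1}$ be $g_l$ followed by the contraction of that ray. Every fiber of
$\varphi_{R_{l+1}}$ in $S\cap E_{l+1}$ meets $S\cap E_l$. So, for
$y\in g_{l+1}(S\cap E_{l+1})$, the space $U(y)$ lies in $\ND(Y_l)$ and vanishes
on $R_{l+1}$. Thus $(\sigma\cup\{R_{l+1}\},g_{l+1})$ is again a stratum.

The process ends at a saturated stratum $(\sigma\cup\{R_s\},g_s)$. By the
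minimality of $\rho_Y$, the image of $W_0:=M\cap E_s$ in $Y_s$ has dimension
zero. So $W_0$ is complete, and
$\NC(W_0)\subset\R\bar R_1+\dots+\R\bar R_s$.

Start at any closed point of $S\cap E_s$ and move along fibers of
$\varphi_{R_s},\dots,\varphi_{R_2}$ in turn. Without leaving $S\cap E_s$, we
reach a point of $E_1\cap\dots\cap E_s$. From that point apply Lemma
\ref{tower} to $R_1,\dots,R_s$ in turn. Since the $\bar R_l$ are independent,
$g$ is finite on the resulting variety. Hence each connected component of $W_0$
contains an irreducible closed set $G$ with
\[
\dim G\geq s,\qquad \NC(G)=\NC(W_0)=\R\bar R_1+\dots+\R\bar R_s.
\]
If $\dim W_0=1$, then $s=1$, and we are done by \eqref{ruled}. So assume
$\dim W_0\geq2$. We can then fix such a $G$ with $\dim G\geq2$; if $s=1$, take
a component of $W_0$. Let $V\subset\ND(Y)$ be the annihilator of $\NC(W_0)$. It
has codimension $s$.

\smallskip
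\emph{Step 2: a first ray transverse to $W_0$.}
Let $w_0$ be the generic point of $G$, and let $P_0$ be $(W_0,w_0)$-minimal. By
\eqref{large}, $U(P_0,w_0)\cap V\neq0$. Proposition \ref{key} gives $R\in\sR$
with $W_1:=W_0\cap E_R\neq\emptyset$, and a nef class $P'$ which is ample on
$W_0$ and vanishes on $R$. The curves of \eqref{ruled} do not lie in $W_0$, so
$E_s\cdot R>0$.

If $E_R$ is numerically trivial on $W_0$, it contains a connected component of
$W_0$. Otherwise it meets $G$. In both cases $\dim W_1\geq\max\{s-1,1\}$. Take
$w_1\in W_1$ with $\dim w_1=\dim W_1$, take a $(W_1,w_1)$-minimal class
$P_1\in U(P',w_1)$, and put $U_1:=U(P_1,w_1)$. The space $U_1$ vanishes on $R$.

\smallskip
\emph{Step 3: $U_1\cap V=0$.}
Suppose that $0\neq D\in U_1\cap V$. Proposition \ref{key} gives a ray
$R^*\in\sR$ and a class $P''\in U_1$, ample on $W_1$. Start at a closed point
of $S$ over $W_1\cap E_{R^*}$, and apply Lemma \ref{tower} first to $R$ and
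then to $R^*$. The morphism $g$ is finite on the resulting variety. Let
$G^*\subset M$ be its image.

In case (A) we have $\dim G^*\geq2$, so $G^*\cap E_s\subset W_0$ contains a
curve. Its class lies in $\R\bar R+\R\bar R^*$ and is killed by $D$, so it lies
in $\bar R$. This contradicts the ampleness of $P'$ on $W_0$. In case (B),
using the partner if necessary, we have $\dim G^*\geq3$, and $P''$ is
numerically trivial on $G^*$. Then $G^*\cap E_s\cap E_R\subset W_1$ contains a
curve, which contradicts the ampleness of $P''$ on $W_1$.

\smallskip
\emph{Step 4: the remaining case.}
Now $\dim U_1\leq s\leq\dim W_1+1$. By \eqref{large} this forces $\dim W_1=1$
and $\dim U_1=s=2$. Let $C$ be the closure of $w_1$. By \eqref{large}, $P_1$ is
also $(C,w_1)$-minimal, and some nonzero class in $U_1$ is trivial on $C$.
Apply Proposition \ref{key} once more, reusing the names $R^*$ and $P''$. Then
$E^*:=E_{R^*}$ meets $C$, the class $P''$ is ample on $C$ and vanishes on
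$R^*$, and $U_1=\R P''+\R E^*$.

We show that $E_R\cdot R^*>0$. Otherwise $R$ and $R^*$ are orthogonal, so
$S\cap E_R$ is a union of fibers of $\varphi_{R^*}$. Let $g'$ be $g$ followed
by the contraction of $\bar R$. Since $E_s\cdot R>0$, the set $g'(S\cap E_R)$
is the image of $W_1$, and so it has dimension one. Hence the nontrivial fibers
of $\varphi_{R^*}$ in $S\cap E_R$ are one-dimensional, and one of them maps
onto a component of $g'(S\cap E_R)$. This component lies in $E^*$. At a general
closed point of it we get a contradiction with Lemma \ref{escape}, applied to
$\sigma\cup\{R\}$ and $g'$. It follows that
\[
\dim\NC(M\cap E^*)\leq\dim\NC(M\cap E_R)+1\leq\dim\NC(W_0)+2=4.
\]

Let $h\colon Y\to Y'$ be the contraction defined by $P''$, and let $y'$ be the
image of a closed point of $C\cap E^*$. The space $U(y')$ lies in $U_1$ and
vanishes on $R^*$, so it is $\R P''$. Thus $hg$ is full at $y'$, and
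$\rho_{Y'}=1$. By Lemma \ref{cover} (\ref{cover2}), the fiber $h^{-1}(y')$ is
covered by prime divisors of classes $aP''+cE^*$, each negative on some ray of
$\sR$ contracted by $hg$. If $c>0$, the divisor is negative on $R^*$, so it is
$E^*$. If $c<0$, it is $E_{R'}$ for some $R'\in\sR$ with $P''\cdot R'=0$ and
$E^*\cdot R'>0$. Any other such divisor with $c<0$ is negative on the same
$R'$, so there is at most one.

Hence $F:=M\cap h^{-1}(y')$ satisfies $\dim\NC(F)\leq5$. By \eqref{ruled},
Claim \ref{span} applies to $F$ and gives $\rho_Y\leq6$. But $\dim M\geq2$, so
$\rho_Y>9$ by \eqref{large}. This is a contradiction.
\end{proof}

By Claim \ref{curves}, for every $R\in\sR$ the nontrivial fibers of
$\varphi_R$ in $S$ are one-dimensional. In particular $R$ is short. By Lemma
\ref{escape}, a curve of $M\cap E_R$ is not an irreducible component of $M$. So
$M$ has an irreducible component $\Sigma$ of dimension two. If $E_R$ meets
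$\Sigma$, it does so in curves with classes in $\bar R$. Claim \ref{span}
therefore gives $\NC(\Sigma)=\NC(Y)$, and \eqref{large} gives $\rho_Y>9$. In
particular every $E_R$ meets $\Sigma$, and there is $c_R>0$ such that
\begin{equation}\label{form}
D\cdot E_R\cdot\Sigma=c_R\,(D\cdot\beta_R)\qquad\text{for all }D\in\ND(Y).
\end{equation}

\begin{claim}\label{complete}
The surface $\Sigma$ is complete.
\end{claim}

\begin{proof}[Proof of Claim \ref{complete}]
Otherwise $\Sigma\to T$ is not constant, and the divisors $E_R|_\Sigma$ lie in
its closed fiber. So their intersection matrix is negative semidefinite. Fix
$R\in\sR$. If $E_R$ vanishes on all other rays of $\sR$, put $B:=E_R$; then
$-B$ is nef.

If not, choose $R'\in\sR$ with $E_R\cdot R'>0$, and put $B:=E_R+E_{R'}$. By
\eqref{form}, also $E_{R'}\cdot R>0$. So $B$ is nonnegative on $\beta_R$ and
$\beta_{R'}$, and $B^2\cdot\Sigma\geq0$. Semidefiniteness and \eqref{form} show
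that $B$ vanishes on all of $\sR$.

In both cases $B$ contains $\Gamma$. Claim \ref{curves} then gives
$\rho_Y=\dim\NC(M)\leq2$, a contradiction.
\end{proof}

Let $Z$ be an irreducible component of $S$ mapping onto $\Sigma$. It is
complete. Put $d:=\dim Z-2$ and $L:=-K_X$, and define
\[
q(D,D'):=L^d\cdot D\cdot D'\cdot Z\qquad(D,D'\in\ND(Y)).
\]
This is a positive multiple of the intersection form of $\Sigma$. By the Hodge
index theorem it has signature $(1,\rho_Y-1)$. Identify $\NC(Y)$ with $\ND(Y)$
by $q$. By \eqref{form}, $E_R$ becomes a positive multiple of the image of
$\beta_R$. So the nef cone of $Y$ and the images of the $\beta_R$ satisfy the
hypotheses of Lemma \ref{hyp}.

Let $R\in\sR$. Lemma \ref{hyp} (\ref{hyp1}) gives $R'\in\sR$ with
$E_R\cdot\beta_{R'}=E_{R'}\cdot\beta_R=1$. By Claim \ref{curves} and Lemma
\ref{conic}, $\varphi_R(Z\cap E_R)$ has dimension $d$. Since $L+E_R$ is a
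pullback under $\varphi_R$, we have $(L+E_R)^{d+1}\cdot E_R\cdot Z=0$. The
terms containing $E_R^3$ vanish because $g(Z)$ is a surface. Hence
\[
\frac{L^{d+1}\cdot E_R\cdot Z}{d+1}=-q(E_R,E_R).
\]
Define $\Lambda\in\ND(Y)$ by $q(\Lambda,D)=(L^{d+1}\cdot D\cdot Z)/(d+1)$. The
last equation says that $\Lambda\cdot\beta_R=-E_R\cdot\beta_R=1$ for every
$R\in\sR$. Lemma \ref{hyp} (\ref{hyp2}) gives $\rho_Y\leq9$. This contradiction
proves Proposition \ref{germ}.
\end{proof}

The second step places the classes which are trivial on a subvariety in a germ
whose dimension depends only on the codimension.

\begin{proposition}\label{reduce}
Let $X$ be as in Theorem \ref{mainthm}, let $Z\subset X$ be a subvariety of
codimension $j\geq1$, and let $V\subset\ND(X)$ be the annihilator of $\NC(Z)$.
Then there are a contraction $X\to Y$ and a point $y\in Y$ such that
$\dim X_y\leq3j-1$ and $V\to\ND(X_y)$ is injective.
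\end{proposition}

\begin{proof}
We use Proposition \ref{key} with $g=\mathrm{id}_X$. We construct subvarieties
$Z=W_0\supset W_1\supset\cdots$ with generic points $w_i$, and
$(W_i,w_i)$-minimal classes $P_i$. Put $U_i:=U(P_i,w_i)$.

Choose any such $P_0$. Suppose that there is a nonzero
$D_i\in V\cap U_{i-1}$. Proposition \ref{key} gives a nef class
$P_i'\in U_{i-1}$, a ray $R_i$, and possibly a partner $R_i'$. Assign to this
step one type, (A) or (B), according to the alternative obtained. Let $W_i$ be
an irreducible component of $W_{i-1}\cap E_{R_i}$, and choose $P_i$ in
$U(P_i',w_i)$. Then $U_i\subset U_{i-1}$, and $U_i$ vanishes on $R_i$. It also
vanishes on $R_i'$, since $E_{R_i'}$ meets every nontrivial fiber of
$\varphi_{R_i}$.

As $E_{R_i}\in U_{i-1}\setminus U_i$, the process stops after some number $m$
of steps, with $V\cap U_m=0$. Let $y$ be the image of $w_m$ under the
contraction defined by $P_m$. The variety $W_i$ has codimension at most $j+i$,
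and $P_m$ is ample on $W_m$. So $\dim X_y\leq j+m$, and it remains to prove
$m\leq2j-1$. We may assume $m\geq1$. Write $m=m_A+m_B$ according to the types,
and fix a closed point $x\in W_m$.

Starting from $x$, apply Lemma \ref{tower} to the rays of type (A) only, in
order. We get a subvariety $G\ni x$ with $\dim G\geq m_A$, such that $\NC(G)$
is spanned by these rays. For such a ray, $D_i$ vanishes on the earlier rays
but not on $R_i$. So no nonzero element of $\NC(G)$ is killed by $V$, and
$G\cap Z$ is finite. Since $X$ is smooth, $m_A\leq\dim G\leq j$.

Starting from $x$ again, apply Lemma \ref{tower} to all the steps, in order. We
get a subvariety $G'\ni x$ with $\dim G'\geq m+m_B$. The class $P_m'$ vanishes
on all the rays used, and it is ample on $W_{m-1}$. So $G'\cap W_{m-1}$ is
finite, and $m+m_B\leq j+m-1$. Hence $m_B\leq j-1$ and $m\leq2j-1$.
\end{proof}

Theorem \ref{mainthm} (\ref{main1}) is the case $T=\Spec\C$ of Proposition
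\ref{germ}. Since $b$ is increasing, Propositions \ref{germ} and \ref{reduce}
give
\[
\delta(Z)=\dim V\leq\rho_{X_y}\leq b(3j-1),
\]
which is (\ref{main2}). For a ray $R$ of type $(n-1,k)$, let $Z$ be a component
of a general fiber of $E_R\to\varphi_R(E_R)$. It has codimension $k+1$, and
$\delta(Z)=\rho_X-1$. For a surjection $X\to Y$ with $\dim Y=k$, let $Z$ be a
component of a general fiber. It has codimension $k$, and
$\delta(Z)\geq\rho_Y$. This gives (\ref{main3}), and Theorem \ref{mainthm} is
proved.

\end{document}
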